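\documentclass[11pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
\newcommand{\sA}{\mathsf A}
\newcommand{\se}{\mathsf e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator*{\avg}{avg}

\title{Generic long-range correlations in lattice gases\\ without detailed balance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
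\maketitle

\begin{abstract}
We consider exclusion processes on $\Z^d$, $d\ge3$, whose rates are an arbitrary small, local, reflection symmetric perturbation of those of the symmetric simple exclusion process. No gradient condition, monotonicity or knowledge of invariant measures is assumed. We prove that there is exactly one ergodic stationary measure at each density, and that its covariance has the scaling limit given by fluctuating hydrodynamics. For generic anisotropic rates, and in particular for Kawasaki dynamics with direction-dependent high temperatures, this limit is a quadrupole kernel of order $|x|^{-d}$ and correlations are not summable. This confirms for these models a prediction of Garrido, Lebowitz, Maes and Spohn. The main tool is a multiscale conjugation of the generator, controlled at all scales for a fixed strength of the perturbation.
\end{abstract}

\section{Introduction}

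In equilibrium and at high temperature, the correlations of a lattice gas decay exponentially. They are expected to become long range when the dynamics conserves particles and violates detailed balance. One mechanism is a density gradient imposed by reservoirs~\cite{Sp}. For the symmetric simple exclusion process (SSEP), Bodineau and Dagallier~\cite{BD} proved large deviation bounds for the resulting correlations. They compare unknown invariant measures with Gaussian perturbations of a product measure, and they stress how little has been proved about steady state correlations of general lattice gases.

A second mechanism needs no reservoir. Garrido, Lebowitz, Maes and Spohn~\cite{GLMS} predicted that the homogeneous stationary states of a generic anisotropic conservative dynamics have correlations of order $|x|^{-d}$, however high the temperature; see also~\cite{ZWLV,GLS} and the simulations in~\cite{CGLV}. The standard example is the Kawasaki dynamics in which exchanges in different directions occur at different temperatures.

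The closest earlier work is that of Maes and Redig~\cite{MR}. They expand around the SSEP for the class of models considered here, prove convergence for short times, and obtain the power law from the formal long-time limit of the expansion. To our knowledge, the stationary states have not been controlled at any fixed strength of the perturbation, and even their uniqueness was open. Recent results on non-equilibrium fluctuations~\cite{JM,LS} and on non-gradient models~\cite{FGW} rely on explicit reference measures. Our models have no known invariant measure and in general are not attractive. They also have no spectral gap, so perturbation theory for non-conservative dynamics does not apply.

Our goal is to construct and classify these stationary states and to prove the predicted behaviour, in dimension $d\ge3$. Rather than guess the invariant measure, we simplify the generator by local changes of basis, one length scale at a time.

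Local conjugations are a classical tool for gapped systems, see~\cite{DFFR} and, for Markov generators, \cite{DS}. A different renormalisation of a conservative system appears in~\cite{BK}. Controlling marginal couplings by Ward identities is an idea from fermionic renormalisation~\cite{BM}. Our square function estimate is a many-particle analogue of Dorronsoro's theorem~\cite{Do} and of multiscale Poincar\'e inequalities~\cite{AKM,FGW}. Averaged conditional expectations are used as cutoffs in~\cite{GGM,FGW}.

The article is organised as follows. Section~\ref{s2} states the results. Section~\ref{s3} constructs one step of the conjugation. Section~\ref{s4} follows observables through it and shows that it can be iterated indefinitely. The theorems are deduced in Section~\ref{s5}. The appendices prove the required estimates on the SSEP.

\section{Notations and results}\label{s2}

\subsection{The microscopic model}

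For $\eta\in\{0,1\}^{\Z^d}$ and $b=\{x,y\}$, let $\eta^b$ be $\eta$ with $\eta_x,\eta_y$ exchanged. Set
\[
P_bf(\eta)=\tfrac12\big(f(\eta)-f(\eta^b)\big),\qquad \cL=-\sum_bc_bP_b,\qquad \eps=\sup_{b,\eta}|c_b(\eta)-1|,
\]
where the sum is over nearest neighbour bonds. We assume that $c_b$ depends only on sites within distance $r_0$ of $b$. We also assume that the family $(c_b)$ is invariant under the translations $\tau_x$ and under each reflection $x_i\mapsto-x_i$. Invariance under rotations is not required. The SSEP corresponds to $\eps=0$. We write $\nu_\rho$ for the Bernoulli product measure, $\chi=\rho(1-\rho)$ and $\bar\eta_x=\eta_x-\rho$.

\subsection{Heuristics}

Density fluctuations should follow the equation $\partial_tY=\frac12\sum_iD_i\partial_i^2Y+\sum_i\sqrt{\sigma_i}\,\partial_i\xi_i$, with $\xi_i$ independent white noises. Its stationary structure factor is $\sum\sigma_ik_i^2/\sum D_ik_i^2$. Under detailed balance the Einstein relation makes $\sigma_i/D_i$ independent of $i$. Otherwise nothing forces this, and the structure factor is discontinuous at $k=0$.

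\subsection{Stationary measures and their correlations}

\begin{theorem}\label{T1}
Let $d\ge3$. There is $\eps_0(d,r_0)>0$ such that the following holds for $\eps\le\eps_0$. There is a weakly continuous family $(\mu_\rho)_{\rho\in[0,1]}$ of stationary probability measures with $\mu_\rho(\eta_0)=\rho$, which are invariant under translations and reflections and are spatially mixing. Every translation invariant stationary probability measure is a mixture of the $\mu_\rho$.
\end{theorem}

Let $C_\rho(x)=\mu_\rho(\bar\eta_0\bar\eta_x)$.

\begin{theorem}\label{T2}
Let $d\ge3$, $\eps\le\eps_0$ and $\rho\in(0,1)$. There are numbers $D_i=1+O(\eps)$ and $\sigma_i=\chi(1+O(\eps))$ such that, for all $\Psi\in C_c^\infty(\R^d)$,
\begin{equation}\label{lim}
\lim_{R\to\infty}\sum_xC_\rho(x)\Psi(x/R)=\int_{\R^d}\frac{\sum_i\sigma_ik_i^2}{\sum_iD_ik_i^2}\,\hat\Psi(k)\frac{dk}{(2\pi)^d}.
\end{equation}
\end{theorem}

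Put $|x|_D^2=\sum x_i^2/D_i$. Away from the origin, \eqref{lim} says that $R^dC_\rho(R\,\cdot)$ converges as a distribution to the quadrupole kernel
\[
\frac{1}{|\mathbb S^{d-1}|\sqrt{\det D}\;|x|_D^{d}}\sum_i\frac{\sigma_i}{D_i}\Big(1-\frac{d\,x_i^2}{D_i|x|_D^2}\Big).
\]
If the ratios $\sigma_i/D_i$ are not all equal, this kernel is non-zero and $\sum_x|C_\rho(x)|=\infty$, since a summable $C_\rho$ would rescale to a Dirac mass. The next result shows that this is the generic situation. Let $\se_i(k)=2-2\cos k_i$ and $\se=\sum\se_i$. With $\int$ the average over $[-\pi,\pi]^d$, let $I=\frac12\int(\se_1-\se_2)^2/\se\in(0,2)$.

\begin{theorem}\label{T3}
Fix $d\ge3$, $\rho\in(0,1)$ and rates $c_b=1+\beta\mathsf a_b+O(\beta^2)$ as above. Let $\Gamma(y)=-\nu_\rho\big(\sum_b\mathsf a_bP_b(\bar\eta_0\bar\eta_y)\big)$ and $B_i=-\frac12\sum_yy_i^2\Gamma(y)$. As $\beta\to0$,
\begin{equation}\label{first}
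\frac{\sigma_i}{D_i}-\frac{\sigma_l}{D_l}=\beta\Big(B_i-B_l+\frac1{2-I}\int\frac{(\se_i-\se_l)\hat\Gamma}{\se}\Big)+o(\beta).
\end{equation}
In particular, let $\mathcal H=-\sum_{\{x,y\}}\eta_x\eta_y$ be the nearest neighbour Ising energy, and let $c_b=\exp\big[-\frac12\beta t_i(\mathcal H(\eta^b)-\mathcal H(\eta))\big]$ for bonds in direction $i$. Then the bracket equals $4d\chi^2(t_i-t_l)/(2-I)$. Hence, unless all $t_i$ are equal, correlations are not summable for any small enough $\beta\ne0$.
\end{theorem}

The bracket in \eqref{first} is a non-zero linear form in $\mathsf a$. Correlations are therefore long range for every direction of perturbation outside a hyperplane.

\subsection{The method}

The SSEP generator $-H$ is, up to sign, the Heisenberg ferromagnet. It has a ground state at each density and no gap. Call a function affine on a cube if it is linear in the centre of mass of the particles in that cube. Local perturbations which vanish on affine functions, on the left and on the right, are harmless: their sum over all scales is form bounded by $H$. We push the rest of the perturbation to the next scale by a local conjugation. Everything contracts in this step except two marginal couplings, which correspond to $\sigma$ and $D$. Particle conservation gives exact identities which tie these couplings to the microscopic rates and prevent them from drifting. All estimates are in operator norm, so they are uniform in the density and atypical configurations need no separate treatment.

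\subsection{Conclusion and perspectives}

The asymptotics \eqref{lim} are proved in the sense of distributions, not pointwise. The assumption $d\ge3$ is used through Hardy's inequality, and $d=2$ remains open. So do driven gases, for which a reflection symmetry is lost. We do not treat the hydrodynamic limit.

\section{Main ingredient: the multiscale conjugation}\label{s3}

In this section and in the appendices $C$ depends only on $d$, unless indicated. Constants never depend on $\rho$.

\subsection{Operators and norms}

We work on a torus $\T$ whose side is a large even multiple of the largest length in play. Scalar products and norms are those of $L^2(\nu_\rho)$. Our operators conserve the number of particles, so their adjoints and norms do not depend on $\rho$. An operator is \emph{supported} in $X$ if it acts on the sites of $X$ only. Define
\[
H_X=\sum_{b\subset X}P_b,\qquad H=H_\T,\qquad M=-\cL^*=\sum_bP_bc_b,\qquad \|\nabla f\|_X^2=\la f,H_Xf\ra .
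\]
Let $N_X$ be the number of particles in $X$, and $E_X$ the average over permutations of $X$. Let $Q_r=[-r,r]^d$. A cube \emph{at scale $\ell$} has side comparable to $\ell$. The spectral gap of the SSEP equals that of one particle~\cite{CLR}, so $1-E_X\le C\ell^2H_X$ on such a cube. We put $\kappa_\ell=(\chi\ell^d)^{1/2}$. Comparing hypergeometric and binomial weights gives the following fact.

\smallskip\noindent(E) \emph{If $f$ depends on at most $0.9|X|$ sites of $X$, its $L^2$ norm given $N_X=m$ is at most $C$ times its $L^2(\nu_{m/|X|})$ norm.}\smallskip

For a cube $X$ at scale $\ell$ and $K\ge1$, let
\[
\omega(K)=(1+\log K)^{-3},\qquad \Lambda_K=\big(K^2+\omega(K)^2\ell^2H_X\big)^{1/2},\qquad \Lambda=\Lambda_1 .
\]
Set $\|f\|_s=\|\Lambda^sf\|$ and $\|f\|_*=\sup_K\|\Lambda_K^{-1}f\|$, and let $\|\cdot\|_\omega$ be the norm dual to $\|\cdot\|_*$. It is only slightly weaker than $\|\cdot\|_1$:
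\begin{equation}\label{om}
c_q\|f\|_q\le\|f\|_\omega\le K\|f\|_0+\omega(K)\|f\|_1\qquad(q<1,\ K\ge1).
\end{equation}
For an operator, set
\[
\tn V=\ell^2\sup_{K,K'}\|\Lambda_K^{-1}V\Lambda_{K'}^{-1}\|,\qquad\text{so that}\qquad \ell^2|\la g,Vf\ra|\le\tn V\,\|g\|_\omega\|f\|_\omega .
\]
An operator bounded for $\|\cdot\|_0$ and $\|\cdot\|_1$ is bounded for each $\|\Lambda_K\cdot\|$ and for $\|\cdot\|_\omega$, and dually for negative indices. Enlarging $X$ increases $\|\cdot\|_1$ and $\|\cdot\|_\omega$, and decreases $\|\cdot\|_{-1}$, $\|\cdot\|_*$ and $\tn\cdot$. As $\omega(K^C)\asymp\omega(K)$, a factor $K^C$ in front of $\|f\|_0$ is as good as $K$.

If $X$ has centre $z$, let $p_X^i=\sum_{x\in X}(x_i-z_i)\eta_x$. The space $\cP_X$ of \emph{affine functions} consists of the $F_0+\sum_iF_ip^i_X$, where the $F_i$ depend on $N_X$ and on the sites outside $X$. It decreases with $X$. The orthogonal projection $\Pi_X$ onto it maps $\|\cdot\|_0$ boundedly to $\|\cdot\|_1$. Define
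\[
|f|_X=\ell^{-1}\inf_{p\in\cP_X}\|f-p\|_\omega,\qquad \Ex_X(f)=\inf_{p\in\cP_X}\|\nabla(f-p)\|_X .
\]
The spectral gap gives $|f|_X\le C\Ex_X(f)$.

\subsection{The normal form}

Fix large integers $L,\ell_0$, and let $\ell_j=\ell_0L^j$ and $\sA=2^{d+2}$. For $z\in\ell_j\Z^d$ let $X_{j,z}=z+Q_{\sA\ell_j}$. The \emph{colour} of $z$ is $z/\ell_j$ modulo $2$, and $\avg_z$ is the average over the $2^d$ colours. All families indexed by such $z$ are covariant under reflections in the hyperplanes $\{x_i=n\ell_j\}$, $n\in\Z$. In particular each term is symmetric about its own centre, and the family has period $2\ell_j$. Fix a smooth $\phi\ge0$, even in each variable and supported in $Q_{0.6}$, whose integer translates sum to one. Let $\phi_{j,z}=\phi((\cdot-z)/\ell_j)$. Functions are evaluated on a bond at its midpoint.

We construct operators $u_j$ such that, with $U_j=u_1\cdots u_j$,
\begin{equation}\label{NF}
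M_j:=U_j^{-1}MU_j=H+\sum_{i\le j}\sum_zW_{i,z}+\sum_zV_{j,z}.
\end{equation}
Each term is supported in the cube $X$ with the same indices, and
\begin{equation}\label{NF2}
W=(1-\Pi_X)W(1-\Pi_X),\qquad E_XV=0,\qquad (1-\Pi_X)V(1-\Pi_X)=0 .
\end{equation}
At level $0$ we split $\sum_b\phi_{0,z}(b)P_b(c_b-1)$ according to \eqref{NF2}. Writing $V'=V(1-E_X)$, we measure sizes by
\[
w_j=\max_z\tn{W_{j,z}},\qquad\gamma_j=\max_z\tn{V_{j,z}E_{X_{j,z}}},\qquad v_j=\max_z\tn{V'_{j,z}} .
\]
At level $0$ they are $O(\eps)$. The \emph{marginal couplings} are
\[
\hat\sigma^i_j=\frac1{\chi\ell_j^d}\avg_z\sum_{x,y}(x_i-y_i)^2\la\bar\eta_x\bar\eta_y,V_{j,z}1\ra,\qquad
\hat D^i_j=\frac1{\chi\ell_j^d}\avg_z\la p^i_{X_{j,z}},V'_{j,z}p^i_{X_{j,z}}\ra .
\]
We write $\hat\sigma_j,\hat D_j$ for the suprema of their absolute values over $i$ and $\rho$.

\begin{proposition}\label{main}
There are $L,\ell_0,\eps_0,C$, depending on $d$ and $r_0$, such that for $\eps\le\eps_0$ the normal form exists at all levels and $\gamma_j+v_j+w_j\le C\eps$.
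\end{proposition}

The proof is completed in Section~\ref{sW}.

\subsection{Estimates on the SSEP}

The five lemmas below are proved in the appendices. We abbreviate $|f|_{i,z}=|f|_{X_{i,z}}$.

\begin{lemma}[Square function]\label{SQ}
For any set of indices $(i,z)$, $\sum|f|_{i,z}^2\le C\sum_b\|P_bf\|^2$. Here $b$ runs over the bonds of the corresponding cubes, dilated by a factor depending on $d$.
\end{lemma}

Thus $W=\sum_{i\le j}\sum_zW_{i,z}$ satisfies, uniformly in $j$,
\begin{equation}\label{form}
|\la g,Wf\ra|\le C\max_iw_i\,\|\nabla g\|\,\|\nabla f\| .
\end{equation}

The $u_j$ are built from \emph{gates}, which we describe at scale $\ell$ around the origin. Let $\varrho$ be an $\ell^{2k}$ norm with $|x|_\infty\le\varrho(x)\le1.01|x|_\infty$. Let $\square=Q_{0.8\ell}$, $Z_r=\{\varrho\le r\}$, $E_r=E_{Z_r}$ and $\chi_r=N_{Z_r}(|Z_r|-N_{Z_r})/(|Z_r|(|Z_r|-1))$. Let $y^i=c\sum_x\phi(x/\ell)x_i\eta_x$, with $c\sum_x\phi(x/\ell)x_i^2=1$. Fix a smooth bump $\tilde w\ge0$ supported in $[0.9,0.95]$, and let $\mathsf w_\pm$ be the probability measures proportional to $\tilde w(r/\ell)\,dr/(|Z_r|\pm1)$. For $h$ supported in $Q_{0.7\ell}$ with $E_{Q_{0.7\ell}}h=0$, define
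\[
G^0[h]=\int hE_r\,\mathsf w_+(dr),\qquad G^i[h]=\int h\chi_r^{-1}E_ry^i\,\mathsf w_-(dr).
\]
Since $E_r(y^ip^k)=\delta_{ik}\chi_r$, and $h=0$ when $\chi_r=0$,
\begin{equation}\label{act}
G^0[h]1=h,\qquad G^i[h]1=0,\qquad G^i[h]p^k=\delta_{ik}h .
\end{equation}
A gate is one of $G^0[h]$, $G^i[h]$, $G^i[h]^*$. With $\|h\|_+=\|h\|_0+\|\ell^2Hh\|_*$ (norms on $\square$), its size $s$ is $\sup_\rho\|h\|_+$ for $G^0$, and $\sup_\rho\|h\|_+/(\ell\kappa_\ell)$ otherwise. We define $s^0$ in the same way with $\|h\|_0$.

\begin{lemma}[Gates]\label{G}
Let $S$ be a gate of size $s$.
\begin{enumerate}
\item[(i)] On any cube at scale $\ell$ containing $Q_\ell$, $S$ and $S^*$ have norm at most $Cs$ for $\|\cdot\|_0$ and $\|\cdot\|_1$. Moreover $\tn{[H,S]}\le Cs$.
\item[(ii)] $S^*f=0$ if $f$ is a function of $N_\square$, or does not depend on the sites of $Q_{0.7\ell}$. If $f$ is supported in $\square$, then $\|S^*f\|_1\le Cs\|f\|_0$ and $\|S^*f\|_0\le Cs\|\Lambda^{-2}f\|_\omega$, the last norm being on $\square$.
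\item[(iii)] If $S=G^i[h]^*$, then $\|\ell^2HSp^k\|_*\le Cs^0\ell\kappa_\ell$.
\item[(iv)] If $\ell=\ell_{j+1}$ and $W$ is as in \eqref{form}, then $\tn{[W,S]}\le C_Ls\max_iw_i$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Local Poisson equation]\label{Po}
Let $m\ge1$, $K\ge C_m$ and let $\ell$ be large. There is a linear map $a\mapsto h$, independent of $\rho$ and commuting with reflections, with the following property. If $a$ is supported in $Q_{0.65\ell}$ and $E_{Q_{0.65\ell}}a=0$, then $h$ is supported in $Q_{0.7\ell}$, $E_{Q_{0.7\ell}}h=0$, and
\[
\|h\|_0\le C_mK^{-1/2}\|a\|_{-1},\qquad \big\|a-\ell^2Hh-(1+K^{-1}\ell^2H_\square)^{-m}a\big\|_*\le C_mK^{-m}\|a\|_{-1}.
\]
Here $\|a\|_{-1}$ is taken on $Q_{0.65\ell}$ and $\|\cdot\|_*$ on $\square$.
\end{lemma}

A \emph{test function of scale $R$} is supported in a cube of side $4R$ and satisfies $R^k|\nabla^k\varphi|\le1$ for $k\le d+2$. A \emph{current} of level $j$ in the direction $e$ is a linear map $T$ from test functions to local functions, with two properties. First, $T\varphi$ is supported within $3\sA\ell_j$ of the support of $\varphi$. Second, $T$ commutes with the reflections of level $j$, up to a sign $-1$ for those reversing $e$. It has \emph{size} $y$ if $\|T\varphi\|_{-1}\le y\kappa_{\ell_j}/\ell_j$ for test functions of scale $\ell_j$. An example is $\cI\varphi=\frac12\sum_x\varphi(x+e/2)(\eta_x-\eta_{x+e})$.

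\begin{lemma}[Averaging of currents]\label{odd}
There is a number $\lambda(T)$, linear in $T$, with $|\lambda(T)|\le Cy$, such that for test functions of scale $R\ge\ell_j$
\[
\|T\varphi-\lambda(T)\cI\varphi\|_{-1}\le Cy\frac{\kappa_R}R,\qquad\|T\varphi-\lambda(T)\cI\varphi\|_{-2}\le Cy\Big(\frac{\ell_j}R\Big)^{1/2}\frac{\kappa_R}R .
\]
The norms are taken on any cube at scale $R$ containing the $C\ell_j$-neighbourhood of the support of $\varphi$. The currents $\sum_z\varphi(z)V'_{j,z}p^i$ and $\sum_z\varphi(z)V'^*_{j,z}p^i$ have size $Cv_j$, and $\lambda=-2\hat D_j^i$.
\end{lemma}

Now put $R=\ell_{j+1}$ and $H_z=H_{X_{j,z}}$. For $z'\in R\Z^d$, let $H_z^{z'}=\sum_{b\subset X_{j,z}}\phi_{j+1,z'}(b)P_b$. We take the origin of the next statement at $z'$.

\begin{lemma}[Averaging of sources]\label{even}
The function $a^0=R^2\sum_zH_z^{z'}H_z^{-1}V_{j,z}1$ satisfies $\|a^0\|_{-1}\le CL^{d/2+1}\gamma_j$. If $\ell_0\ge\ell_0(L,K)$, its projection on the spectral subspace $\{R^2H_\square\le K^2\}$ has norm at most $CK^C(\hat\sigma_j+L^{-1/2}\gamma_j)$.
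\end{lemma}

\subsection{One step of the conjugation}

\begin{proposition}\label{step}
Take $L$ large, then $\ell_0$ large. Suppose that \eqref{NF} holds at level $j$ and that $\theta=\max_{i\le j}(\gamma_i+v_i+w_i)$ is small enough. Then \eqref{NF} holds at level $j+1$, with $u_{j+1}$ built from gates of size at most $s_{j+1}$, and
\begin{gather*}
\gamma_{j+1}\le\tfrac12\gamma_j+C_L(\hat\sigma_j+\theta^2),\qquad v_{j+1}\le\tfrac12v_j+C_L(\hat D_j+\gamma_j+\theta^2),\\
s_{j+1}+\gamma_{j+1}+v_{j+1}+w_{j+1}\le C_L(\gamma_j+v_j).
\end{gather*}
\end{proposition}

\begin{proof}
\emph{Regrouping.} Drop the index $j$, write $E_z=E_{X_{j,z}}$, and set
\[
\bar V_{z'}=\sum_zH_z^{z'}H_z^{-1}V_zE_z+\sum_z\phi_{j+1,z'}(z)V'_z .
\]
Then $\sum_{z'}\bar V_{z'}=\sum_zV_z$. By Lemma~\ref{Bo}(i), $H_z^{z'}H_z^{-1}$ is bounded for $\|\cdot\|_0$. It is clearly bounded for $\|\cdot\|_{-1}$, hence for $\|\cdot\|_*$. At scale $R$ the two sums above therefore have norms $\tn\cdot$ at most $C_L\gamma_j$ and $C_Lv_j$. We have $R^2\bar V_{z'}1=a^0$. Put
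\[
a^i=R^2\sum_z\phi_{j+1,z'}(z)V'_zp^i,\qquad\tilde a^i=R^2\sum_z\phi_{j+1,z'}(z)V'^*_zp^i .
\]

\emph{The gates.} Let $K=L^\alpha$, with $\alpha(d)>0$ so small that $K$ and the factor $K^C$ in Lemma~\ref{even} are at most $L^{1/4}$. Fix $m(d)$ with $K^{m-1}\ge L^{d/2+2}$. Let $h^0,h^i,\tilde h^i$ be given by Lemma~\ref{Po}. The operator $(1+K^{-1}R^2H_\square)^{-m}$ maps $\|\cdot\|_{-2}$ to $\|\cdot\|_0$ with norm at most $K$. On $\{R^2H_\square>K^2\}$ it maps $\|\cdot\|_{-1}$ to $\|\cdot\|_0$ with norm at most $CK^{1-m}$. Lemmas~\ref{odd} and~\ref{even} thus give
\begin{equation}\label{rem}
\begin{aligned}
\|a^0-R^2Hh^0\|_*&\le C_L\hat\sigma_j+CL^{-1/4}\gamma_j,\\
\|a^i-R^2Hh^i\|_*+\|h^i\|_0&\le\big(C_L\hat D_j+CK^{-1/2}v_j\big)R\kappa_R,
\end{aligned}
\end{equation}
and the same for $\tilde a^i,\tilde h^i$. Define
\[
S_{z'}=-G^0[h^0]-\sum_iG^i[h^i]+\sum_iG^i[\tilde h^i]^* .
\]
The first gate has size at most $C_L\gamma_j$, and the others at most $C_Lv_j$.

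\emph{The conjugation.} Gates of the same colour are at distance at least $0.1R$. They commute, and no term of $M_j$ meets two of them. Let $u_{j+1}$ be the product over the colours, in a fixed order, of $\prod_{z'}(1+S_{z'})$. Let $u_>$ denote the product over the colours that come after that of $z'$. Telescoping over colours,
\[
u_{j+1}^{-1}M_ju_{j+1}=H+W+\sum_{z'}\tilde V_{z'},\qquad\tilde V_{z'}=\bar V_{z'}+u_>^{-1}(1+S_{z'})^{-1}[M_j,S_{z'}]u_> .
\]
The family $\tilde V$ is covariant. Each term is supported in $X=X_{j+1,z'}$, and $E_X\tilde V_{z'}=0$ because $S^*1=0$ and $M_j^*1=0$. By Lemma~\ref{G}(i) and (iv),
\[
\tn{\tilde V_{z'}-\bar V_{z'}-[H,S_{z'}]}\le C_L\theta(\gamma_j+v_j).
\]
We split $\tilde V_{z'}=W_{j+1,z'}+V_{j+1,z'}$ according to \eqref{NF2}. This gives the last bound of the statement.

\emph{Contraction.} The number $\gamma_{j+1}$ is controlled by $\tilde V1$, and $v_{j+1}$ by $\tilde Vp^i$ and $\tilde V^*p^i$, in each sector $\{N_X=m\}$. In such a sector $\|p^i\|\asymp R\kappa_R$, with $\rho=m/|X|$. By \eqref{act}, $R^2(\bar V+[H,S])1=a^0-R^2Hh^0$. So (E) and \eqref{rem} give the first bound.

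For the second, the first sum in $\bar V$ and the gate $G^0$ contribute at most $C_L\gamma_j$. The remaining part of $R^2(\bar V+[H,S])$ sends $p^i$ to
\[
a^i-R^2Hh^i+\sum_kR^2HG^k[\tilde h^k]^*p^i .
\]
We bound this by (E), \eqref{rem} and Lemma~\ref{G}(iii). The adjoint is treated in the same way, exchanging $h$ and $\tilde h$. It remains to take $L$ large.
\end{proof}

\section{Observables and marginal couplings}\label{s4}

From now on constants may depend on $L$ and $\ell_0$, but not on the level. Assume that levels $0,\dots,n$ are constructed and that $\theta=\eps+\max_{j\le n}(\gamma_j+v_j)$ is small. Then $s_j,w_j\le C\theta$ and $s_j\le C^j\eps$. Define the signed measure $\mu^n$ and the vectors $\psi_j$ by
\[
\mu^n(f)=\la f,U_n1\ra=\la U_j^*f,\psi_j\ra,\qquad\psi_j=u_{j+1}\cdots u_n1 .
\]
The operator $U_j^*$ fixes functions of $N_\T$ and enlarges supports by at most $2\sA\ell_j$. It is multiplicative on functions whose enlarged supports are disjoint.

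\subsection{Local functions}

\begin{lemma}\label{loc}
Let $f$ be supported in a cube at scale $\ell_j$, and let $f_i=u_i^*\cdots u_{j+1}^*f$. Then, with $C_d$ depending only on $d$,
\begin{gather}
\|f_i-\nu_\rho(f_i)\|_{-1}\le C(C_d/L)^{i-j}\|f\|_{-1}\quad\text{at scale }\ell_i,\label{l1}\\
|\la f,\psi_j-1\ra|\le C\|f\|_{-1}\sum_{i>j}2^{j-i}s_i,\qquad|\la\ell_j^2Hf,\psi_j\ra|\le C\theta\|f\|_\omega .\label{l2}
\end{gather}
\end{lemma}

\begin{proof}
Each step involves boundedly many gates. So $u_i^*-1$ has norm at most $Cs_i$ for $\|\cdot\|_{-1}$ and $\|\cdot\|_\omega$ on these functions. By \eqref{Ha}, passing to the next scale multiplies the $\|\cdot\|_{-1}$ norm of a centred function by at most $C_d/L$. This gives \eqref{l1}. Summing the changes of the mean gives the first part of \eqref{l2}.

For the second part, write $u_i^*H=Hu_i^*+O^*u_i^*$, where $O=u_i^{-1}Hu_i-H$. This is a sum of local terms with $\tn\cdot\le C\theta$, whose adjoints kill constants. Moreover $\|f_i\|_\omega\le C(2L)^{i-j}\|f\|_\omega$ at scale $\ell_i$. By the first part, step $i$ contributes at most $C\theta L^{2(j-i)}(2L)^{i-j}\|f\|_\omega$. Finally $\nu_\rho(Hf_n)=0$.
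\end{proof}

Let $f$ be a bounded function of bounded range which vanishes on the two constant configurations. Then $\nu_\rho(f)=O(\chi)$, and the part of $f$ of degree at least two in $\bar\eta$ has norm $O(\chi)$. The part of degree one averages to zero under translations, since $\mu^n(N_\T)=\rho|\T|$. Hence
\begin{equation}\label{near}
|\nu_\rho(f)|\le C\chi\|f\|_\infty,\qquad\Big|\frac1{|\T|}\sum_x\mu^n(\tau_xf)-\nu_\rho(f)\Big|\le C\chi\|f\|_\infty\sum_i2^{-i}s_i .
\end{equation}

\subsection{The density and the current}

Let $Y(\varphi)=\sum_x\varphi(x)\bar\eta_x$. Suppose that $\varphi$ has $k>d$ derivatives at scale $R\ge\ell$. By Poincar\'e's inequality on a period cell, its periodisation $\varphi^{\rm per}=\sum_{y\in2\ell\Z^d}\varphi(\cdot+y)$ satisfies
\begin{equation}\label{per}
\ell^{k'}|\nabla^{k'}\varphi^{\rm per}|\le C(\ell/R)^{k-d},\qquad1\le k'\le k .
\end{equation}

\begin{lemma}\label{den}
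Let $\varphi$ be a test function of scale $R\ge\ell_j$ ($d+1$ derivatives suffice). Then $U_j^*Y(\varphi)=Y(\varphi)+\sum_{i\le j}\Xi_i$, where $\Xi_i=\sum_z\xi_{i,z}$ and $\xi_{i,z}$ is supported in $X_{i,z}$, with $\|\xi_{i,z}\|_1\le C\theta\kappa_{\ell_i}\ell_i/R$. At scale $R$,
\[
\|\Xi_i\|_0\le C\theta\kappa_R\ell_i/R,\qquad\|\Xi_i\|_1\le C\theta\kappa_R .
\]
\end{lemma}

\begin{proof}
If $F$ is a sum of terms with supports much smaller than $\ell_i$, then
\begin{equation}\label{tele}
(u_i^*-1)F=\sum_zu_>^*S_z^*F .
\end{equation}
Take $F=U_{i-1}^*Y(\varphi)$, and let $\xi_{i,z}$ be the summand. By Lemma~\ref{G}(ii) we may keep only the terms of $F$ supported in $z+\square$, centre them, and subtract $\varphi(z)$ from $\varphi$. Centred terms with disjoint supports are orthogonal. By induction, what is left has norm at most $C\kappa_{\ell_i}\ell_i/R$. Lemma~\ref{G}(i) and (ii) then bound $\xi_{i,z}$.

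Orthogonality also bounds the variance of $\Xi_i$, and bounded overlap bounds its gradient. Its mean is a periodic linear form in $\varphi$. It is therefore a sum of $2^d$ means of $\xi_{i,z}$ computed with $\varphi^{\rm per}$, which \eqref{per} bounds.
\end{proof}

For each direction $e$, let $J_x=\frac12(c_{x,x+e}-1)(\eta_x-\eta_{x+e})$ and $J\varphi=\sum_x\varphi(x+e/2)J_x$. We say that a current has \emph{strong size} $y$ if it has size $y$ with $\|\cdot\|_0$ in place of $\|\cdot\|_{-1}$.

\begin{lemma}\label{cur}
One has $U_j^*J=\lambda_jU_j^*\cI+\sum_{i\le j}T_i$. Here $T_i$ is a current of level $i$, with $\lambda(T_i)=0$ and strong size $y_i\le C\eps(1+i)^{-3}$. Moreover $\lambda_0=\lambda(J)=O(\eps)$ and $|\lambda_j-\lambda_{j-1}|\le C\eps\theta j^{-3}$.
\end{lemma}

\begin{proof}
Let $T_0=J-\lambda_0\cI$. Given level $j-1$, set
\[
T'=(u_j^*-1)\sum_{i<j}T_i,\qquad T_j=T'-\lambda(T')U_j^*\cI,\qquad\lambda_j=\lambda_{j-1}+\lambda(T') .
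\]
By Lemma~\ref{den}, $U_j^*\cI$ has bounded strong size and $\lambda(U_j^*\cI)=1$. Use \eqref{tele}. In $S_z^*T_i\varphi$ we may cut $\varphi$ off smoothly inside $z+Q_{0.78\ell_j}$. By Lemma~\ref{G}(ii) and \eqref{om},
\[
\|S_z^*T_i\varphi\|_0\le C\theta\big(K\|T_i\varphi\|_{-2}+\omega(K)\|T_i\varphi\|_{-1}\big).
\]
Apply Lemma~\ref{odd} with $K=L^{(j-i)/4}$. This yields $y_j+|\lambda(T')|\le C\theta\sum_{i<j}(j-i)^{-3}y_i$. For small $\theta$ the bounds follow by induction.
\end{proof}

Let $\tilde J=J-\lambda_n\cI$, with local density $\tilde J_x$. Fix a smooth, reflection invariant partition of unity $1=\sum_{j\ge0}\Theta_j$. For $j\ge1$, $\Theta_j$ is smooth at scale $\ell_j$ and supported in $\{20\sA\ell_j\le|x|_\infty\le40\sA\ell_{j+1}\}$. Let $\Psi$ be \emph{smooth at scale $\ell_j$}, meaning that $\ell_j^k\nabla^k\Psi$ is bounded for each $k$. A partition of unity and Fourier series give the following decomposition.

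\smallskip\noindent(P) \emph{$(\Theta_j\Psi)(x-y)$ is a linear combination of products $\varphi(x)\varphi'(y)$ of test functions of scale $\ell_j$, whose supports are at distance between $10\sA\ell_j$ and $C\ell_j$. The absolute values of the coefficients sum to $O(1)$ per cube of side $\ell_j$.}

\begin{lemma}\label{two}
For $1\le j\le n$ and $\Psi$ smooth at scale $\ell_j$,
\[
\Big|\sum_{x,y}(\Theta_j\Psi)(x-y)\mu^n(\bar\eta_x\bar\eta_y)\Big|\le C\chi|\T|,\qquad
\Big|\sum_{x,y}(\Theta_j\Psi)(x-y)\mu^n(\tilde J_x\bar\eta_y)\Big|\le\frac{C\eps\chi|\T|}{j^2\ell_j}.
\]
\end{lemma}

\begin{proof}
It is enough to treat one product in (P), on which $U_j^*$ is multiplicative. Write $\ell=\ell_j$, $\kappa=\kappa_\ell$ and $G=U_j^*Y(\varphi')$. Then $\|G\|_0\le C\kappa$ and $\|G\|_1\le Cj\kappa$. The first bound follows from \eqref{l2}.

For the second, use Lemma~\ref{cur}. The term $(\lambda_j-\lambda_n)U_j^*\cI\varphi$ is covered by the first bound, since $|\lambda_j-\lambda_n|\le C\eps j^{-2}$. Now let $F=T_i\varphi$. Take a cube $X$ around its support which stays away from that of $G$. Let $\fm$ be a cutoff from Lemma~\ref{cut} with $\fm F=F$, vanishing on sets that approach $\partial X$. With $g=\Lambda^{-2}F$ and $h=\fm g$,
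\[
F=\ell^2Hh+F_1,\qquad F_1=h-\ell^2[H,\fm]g .
\]
Lemmas~\ref{odd} and~\ref{cut} give, for some $c>0$,
\[
\|h\|_1\le Cy_i\kappa/\ell,\qquad\|h\|_0+\|F_1\|_{-1}\le Cy_iL^{-c(j-i)}\kappa/\ell .
\]
Write $FG=\ell^2H(hG)+F_1G-h\,\ell^2HG$. By \eqref{l2} and \eqref{om},
\[
|\la FG,\psi_j\ra|\le Cy_i\big((1+j-i)^{-3}+jL^{-c(j-i)}\big)\kappa^2/\ell .
\]
Summing over $i\le j$ gives $C\eps j^{-2}\kappa^2/\ell$.
\end{proof}

\subsection{Ward identities and proof of Proposition~\ref{main}}\label{sW}

Let $\cK$ be an even kernel and $F=\sum_{x,y}\cK(x-y)\bar\eta_x\bar\eta_y$. Write $\nabla_e,\Delta_e$ for the discrete derivatives, and add a superscript $e$ to $\lambda_n$ and $\tilde J$. A direct computation gives
\begin{equation}\label{LF}
\begin{aligned}
\cL F=\sum_e\Big[&(1+\lambda_n^e)\sum_{x,y}\Delta_e\cK(x-y)\bar\eta_x\bar\eta_y+2\sum_{x,y}\nabla_e\cK(x-y)\tilde J^e_x\bar\eta_y\\
&-\nabla_e\cK(0)\sum_xc_{x,x+e}(\eta_x-\eta_{x+e})^2\Big].
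\end{aligned}
\end{equation}

\begin{proposition}\label{Ward}
For every $\delta>0$,
\[
\hat\sigma_n\le\delta\theta+C_\delta(\eps+\theta^2),\qquad\hat D_n\le\delta\theta+C_\delta(\eps+\theta^2+\gamma_n).
\]
\end{proposition}

\begin{proof}
\emph{The coupling $\hat\sigma$.} Let $\cK$ be $x_i^2$ times a smooth even cutoff, equal to one on $Q_{10\sA\ell_n}$ and supported in $Q_{20\sA\ell_n}$. Since $U_nM_n=MU_n$,
\begin{equation}\label{W1}
\chi|\T|\hat\sigma_n^i+\la(U_n^*-1)F,M_n1\ra=-\mu^n(\cL F).
\end{equation}
Decompose $\Theta_j\cK$ by (P), with coefficients of order $\ell_j^2$. Consider one product $f=Y(\varphi)Y(\varphi')$ and expand both factors by Lemma~\ref{den}. The product of the layers $j-k$ and $j-k'$, $k\le k'$, has $\|\cdot\|_0\le C\theta\kappa_{\ell_j}^2L^{-k-k'}$ and $\|\cdot\|_1\le C\theta\kappa_{\ell_j}^2L^{-k}$. By \eqref{om} its norm $\|\cdot\|_\omega$ is at most $C\theta\kappa_{\ell_j}^2L^{-k}(1+k')^{-3}$, which is summable. Hence, at scale $\ell_n$,
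\[
\|(U_n^*-1)f\|_\omega\le C\theta(2L)^{n-j}\kappa_{\ell_j}^2 .
\]
The same holds for $j=0$ and $f=\bar\eta_x\bar\eta_y$, $x\ne y$. Only boundedly many $V_{n,z}1$ pair with this function. The second term in \eqref{W1} is thus at most $C\chi|\T|\theta\gamma_n\sum_j(2/L)^{n-j}\le C\chi|\T|\theta^2$.

We evaluate the right-hand side with \eqref{LF}. Covariances of $\mu^n$ vanish beyond distance $4\sA\ell_n$, and within this distance $\Delta_e\cK=2\delta_{e,e_i}$. They sum to $\chi|\T|$, by conservation of $N_\T$. The products of means contribute $O(\chi|\T|\theta^2)$, by Lemma~\ref{den}. The first term of \eqref{LF} therefore gives $2\chi|\T|(1+O(\eps+\theta^2))$. The second gives $O(\eps\chi|\T|)$, by Lemma~\ref{two} and \eqref{near}. The third gives $-2\chi|\T|(1+O(\eps+\sum2^{-j}s_j))$, by \eqref{near}. The leading terms cancel. Finally $s_j\le C\min(\theta,C^j\eps)$, so $\sum2^{-j}s_j\le\delta\theta+C_\delta\eps$ for every $\delta$.

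\emph{The coupling $\hat D$.} Let $Y=Y(\varphi)$, where $\varphi$ is a fixed smooth bump dilated to scale $R=K\ell_n$. Write $U_n^*Y=Y+\Xi$ and $V=\sum_zV_{n,z}$. We have $M^*Y=HY-\sum_eJ^e(\nabla_e\varphi)$. The identity $\la U_n^*Y,M_nY\ra=\la U_n^*M^*Y,Y\ra$ reads
\[
\la Y,VY\ra=-\la Y,WY\ra-\la\Xi,(H+W+V)Y\ra+\la(U_n^*-1)HY,Y\ra-\sum_e\la U_n^*J^e(\nabla_e\varphi),Y\ra .
\]
We measure all terms in units of $\mathcal N=\kappa_R^2/R^2$.
\begin{itemize}
\item The two terms containing $H$ are $O(\theta/K)$, by Lemma~\ref{den} applied to $\varphi$ and $\Delta\varphi$. The last term is $O(\eps)$, by Lemmas~\ref{cur} and~\ref{odd}.
\item Taylor's formula gives $\sum_z|Y|_{j,z}^2\le C(\ell_j/R)^2\mathcal N$. So $\la Y,WY\ra=O(\theta/K^2)$.
\item One has $\sum_z|\Xi|_{j,z}^2\le C\theta^2(1+n-j)^2\mathcal N$. Indeed, layers $k\ge j$ are bounded by their gradient. For $k<j$, \eqref{om} applied in each cube gains a factor $(j-k)^{-3}$. So $\la\Xi,WY\ra=O(\theta^2)$. Similarly $\la\Xi,VY\ra=O_K(\theta^2)$.
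\item On the left, the terms $V_{n,z}E_z$ contribute $O_K(\gamma_n)$. By Taylor's formula and reflection symmetry, the terms $V'_{n,z}$ contribute $\chi\sum_i\hat D_n^i\int(\partial_i\varphi)^2$, up to $O(\theta/K)$.
\end{itemize}
We use $d$ bumps for which the vectors $(\int(\partial_i\varphi)^2)_i$ are linearly independent, and take $K$ large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{main}]
Write $\theta_n$ for $\theta$. Propositions~\ref{step} and~\ref{Ward}, applied at all levels up to $n$, give for $j\le n+1$
\[
\gamma_j\le C\delta\theta_n+C_\delta(\eps+\theta_n^2),\qquad v_j\le C\delta'\theta_n+C_{\delta'}\big(\eps+\theta_n^2+\max_{i\le n}\gamma_i\big).
\]
Choose $\delta'$ small, then $\delta$ much smaller. We get $\theta_{n+1}\le\frac12\theta_n+C(\eps+\theta_n^2)$. For small $\eps$ this implies $\theta_n\le C\eps$ for all $n$.
\end{proof}

\section{Stationary measures and long-range correlations}\label{s5}

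\subsection{Construction and mixing}

Let $f$ be local. Write $U_j^{-1}fU_j=\sum_{i\le j}f_i$, where $f_0=f$ and $f_i$ is the change produced by $u_i$. The operator $f_i$ is supported in a cube at scale $\ell_i$, which we choose to contain all the gates involved. Put $x_i=\|\Lambda^{-1}f_i\Lambda^{-1}\|$. These gates commute with the number of particles in the cube. So Lemmas~\ref{osc} and~\ref{G}(i) give $x_i\le C\eps\sum_{k<i}L^{k-i}x_k$, whence $x_i\le C_fL^{-i/2}$. In particular $\mu^j(f)=\sum_{i\le j}\la1,f_i1\ra$ converges to a limit $\mu_\rho(f)$. The convergence is uniform in $\rho$ and over the translates of $f$.

Sampling $k$ out of $n$ sites with or without replacement differs by at most $4k/n$ in variation norm~\cite{DF}. Together with Lemma~\ref{osc}, this gives a cube $X$ at scale $\ell_j$ such that
\begin{equation}\label{opl}
\big\|\Lambda^{-1}\big(U_j^{-1}fU_j-\mu_{N_X/|X|}(f)\big)\Lambda^{-1}\big\|\le C_fL^{-j/2}.
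\end{equation}

Now take $\T$ of side $m\ell_n$, with $m$ a fixed large even integer. By \eqref{form} and \eqref{NF2},
\[
|\la g,(M_n-H)h\ra|\le C\eps\|\nabla g\|\big(\|\nabla h\|+\ell_n^{-1}\|h\|\big).
\]
The Lax--Milgram lemma, in each sector, gives $\psi$ with $M_n\psi=0$, $E_\T\psi=1$ and $\|\psi\|_1\le C$. Then $U_n\psi$ has mean one in each sector and is killed by $\cL^*$. By irreducibility it is the stationary density in each sector. Hence $(U_n\psi)\nu_\rho$ is a stationary probability measure of density $\rho$, invariant under translations and reflections. By \eqref{l1}, its expectation $\la U_n^*f,\psi\ra$ of $f$ converges to $\mu_\rho(f)$. So $\mu_\rho$ is a probability measure with the same properties.

Let $f,g$ be local and $|x|$ large. Take the largest $j$ with $|x|_\infty\ge10\sA\ell_j$. Let $F,G$ be $U_j^*f$ and $U_j^*\tau_xg$, centred under $\nu_\rho$. By \eqref{l1}, $\|FG\|_{-1}\le\|F\|_{-1}\|G\|_0\le C(C_d/L)^j2^j$. Applying \eqref{l2} to $FG$, $F$ and $G$, we find
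\begin{equation}\label{mix}
|\mu_\rho(f\,\tau_xg)-\mu_\rho(f)\mu_\rho(g)|\le C_{f,g}\,\eps|x|^{-1/2},\qquad|\mu_\rho(f)-\nu_\rho(f)|\le C_f\eps .
\end{equation}

\subsection{Uniqueness}

Let $\pi$ be stationary and translation invariant. Let $f$ be local, $m_f=\sup_\rho\mu_\rho(f)$ and $F=\sum_x\tau_xf$. Fix $j$, and write $\ell=\ell_j$ and $o=L^{-j/2}$. By \eqref{form} and \eqref{opl}, for $\zeta>0$,
\[
\operatorname{Re}\,U_j^{-1}(-M+\zeta F)U_j\le-\tfrac12H+C\ell^{-d-2}|\T|+\zeta(m_f+C_fo)|\T|+C_f\zeta o\,\ell^{d+2}H .
\]
Take $\zeta=\ell^{-d-2}o^{-1/2}$, with $j$ large. Since $\|U_j^{\pm1}\|\le e^{C_j|\T|}$, the Feynman--Kac formula gives, from any initial configuration,
\[
\log\mathbb E\exp\Big(\zeta\int_0^tF(\eta_s)\,ds\Big)\le C_j|\T|+t\zeta|\T|\big(m_f+C_f\sqrt o\,\big).
\]
Start the process on $\T$ from the restriction of $\pi$ to a cube. By finite speed of propagation, $|\T|^{-1}\mathbb EF(\eta_s)\to\pi(f)$ as $\T$ grows. Apply Jensen's inequality, and let $|\T|$, then $t$, then $j$ tend to infinity. We obtain $\pi(f)\le m_f$. By the Hahn--Banach theorem, $\pi$ lies in the closed convex hull of the compact family $(\mu_\rho)$. This proves Theorem~\ref{T1}.\qed

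\subsection{Scaling limit of the covariance}

Let $n\to\infty$, and put $D_e=1+\lim_n\lambda^e_n$ and $r_e(y)=\mu_\rho(\tilde J^e_0\bar\eta_y)$. For $\Psi$ smooth at scale $\ell_j$, Lemma~\ref{two} gives
\begin{equation}\label{ann}
\Big|\sum_y\Theta_j\Psi\,C_\rho(y)\Big|\le C\chi,\qquad\Big|\sum_y\Theta_j\Psi\,r_e(y)\Big|\le\frac{C\eps\chi}{(1+j)^2\ell_j}.
\end{equation}
We may therefore define
\begin{equation}\label{sig}
\sigma_e=\tfrac12\mu_\rho\big(c_{0,e}(\eta_0-\eta_e)^2\big)+2\sum_{j\ge0}\sum_y\Theta_j(y)\,(y\cdot e-\tfrac12)\,r_e(y).
\end{equation}
By \eqref{near} and \eqref{ann}, $\sigma_e=\chi(1+O(\eps))$.

Let $C^R(\Psi)=\sum_xC_\rho(x)\Psi(x/R)$. By \eqref{ann}, $C^R(\Psi)=O(\log R)$, and $C^R(\Psi)=O(1)$ if $\Psi(0)=0$. Take the expectation of \eqref{LF} under $\mu_\rho$, per unit volume, with the kernel $R^2\cK(\cdot/R)$, where $\cK\in C_c^\infty$ is even. The left-hand side vanishes by stationarity. In the second term we decompose along the $\Theta_j$ and use dominated convergence, by \eqref{ann}. Mixed derivatives drop out by reflection symmetry. We get
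\begin{equation}\label{eqn}
\lim_{R\to\infty}C^R\Big(\sum_iD_i\partial_i^2\cK\Big)=\sum_i\sigma_i\partial_i^2\cK(0).
\end{equation}
Every test function is a multiple of some $\sum D_i\partial_i^2\cK$ plus a function vanishing at $0$. So $(C^R)$ is bounded as a family of distributions. Any limit point is even and positive definite, and its Fourier transform is a positive measure. By \eqref{eqn}, this measure is $(\sum\sigma_ik_i^2/\sum D_ik_i^2)\,dk+c\,\delta_0$. Test the limit against $\Psi(\cdot/R')$, with $\Psi\ge0$ supported in an annulus. The result is bounded in $R'$ by \eqref{ann}, whereas the atom contributes a multiple of $cR'^d$. Hence $c=0$, which proves Theorem~\ref{T2}.\qed

\subsection{First order in the perturbation}

Here $\eps=O(|\beta|)$. By \eqref{mix}, $(C_\rho-\chi\delta_0)/\beta$ is $O((1+|x|)^{-1/2})$, uniformly in $\beta$. Let $C'$ be a pointwise limit along a sequence $\beta\to0$. Stationarity and \eqref{LF} give
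\[
\Delta C'+\sum_iC'(e_i)\Delta_{e_i}\delta_0+\Gamma=0 .
\]
Since $C'$ vanishes at infinity, $\hat C'=(\hat\Gamma-\sum_iC'(e_i)\se_i)/\se$. Integrating against $-\frac12(\se_i-\se_l)$ yields
\begin{equation}\label{Ce}
C'(e_i)-C'(e_l)=-\frac1{2-I}\int\frac{(\se_i-\se_l)\hat\Gamma}{\se}.
\end{equation}
By Lemma~\ref{cur}, $D_e=1+\lambda_0^e+O(\beta^2)$. By \eqref{mix}, $r_e(y)=\nu_\rho((J_0-\lambda_0\cI_0)\bar\eta_y)+O_y(\beta^2)$, where $\cI_0=\frac12(\eta_0-\eta_e)$. The leading term has finite support, and its first moment vanishes because $\lambda(T_0)=0$. With \eqref{ann}, the double sum in \eqref{sig} is thus $o(\beta)$. Therefore, for $e=e_i$,
\[
\sigma_i-\chi D_i=-C_\rho(e)+\tfrac\beta2\nu_\rho\big(\mathsf a_{0,e}(\eta_0-\eta_e)^2\big)-\chi\lambda_0^e+o(\beta)=-C_\rho(e)+\beta B_i+o(\beta).
\]
The last equality is \eqref{LF} for $\cK=x_i^2$, averaged under $\nu_\rho$. With \eqref{Ce}, this proves \eqref{first}.

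For the Ising rates, $\mathsf a_{0,e}=-\frac12t_i(\eta_0-\eta_e)(n_0-n_e)$, where $n_0,n_e$ count the occupied neighbours of $0$ and $e$ outside the bond. Then \eqref{LF} gives
\[
\hat\Gamma=\chi^2\sum_it_i\se_i(2d+1-\se).
\]
So $B_i=(2d+1)\chi^2t_i$, and the integral in \eqref{first} equals $\chi^2(t_i-t_l)((2d+1)I-2)$. This proves Theorem~\ref{T3}.\qed

\appendix

\section{Functional inequalities}

\subsection{Second order estimates}

Let $c_b\ge0$ be weights on the bonds of a cube, and $H^c=\sum c_bP_b$. Three sites cannot be antisymmetrised, so $P_{xy}P_{xy'}+P_{xy'}P_{xy}=\frac12(P_{xy}+P_{xy'}-P_{yy'})$. Hence
\begin{equation}\label{boch}
(H^c)^2=\sum_{b\cap b'=\emptyset}c_bc_{b'}P_bP_{b'}+\sum_xR^c_x,\qquad2R_x^c=\Big(\sum_yc_{xy}\Big)\sum_yc_{xy}P_{xy}-\sum_{\{y,y'\}}c_{xy}c_{xy'}P_{yy'} .
\end{equation}
The octopus inequality of~\cite{CLR} states precisely that $R_x^c\ge0$. So all terms in \eqref{boch} are non-negative.

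In a cube $B$ of side $R\ge3$, decompose $f=E_Bf+f_1+f_2$ orthogonally. Here $f_1=\sum_{x\in B}\psi_x\eta_x$, where the $\psi_x$ depend on $N_B$ and on the outside, and $\sum\psi_x=0$. The three subspaces are invariant under permutations of $B$. For a suitable Hilbert norm $|\cdot|$ on the coefficients,
\begin{equation}\label{one}
\|P_{xy}f_1\|^2=\tfrac12|\psi_x-\psi_y|^2,\qquad\la f_1,R_x^cf_1\ra=\tfrac14\Big|\sum_yc_{xy}(\psi_y-\psi_x)\Big|^2 .
\end{equation}
For $b=\{x,y\}$, the function $E_{B\setminus b}P_bf_2$ is $\eta_x-\eta_y$ times a function of $N_B$ and the outside. It lies in both the second and the third subspace, so it vanishes. The spectral gap on $B\setminus b$ gives
\begin{equation}\label{many}
\|\nabla f_2\|_B^2\le CR^2\sum_{b,b'\subset B,\ b\cap b'=\emptyset}\|P_bP_{b'}f_2\|^2 .
\end{equation}

\begin{lemma}\label{Bo}
Let $X$ be a cube at scale $\ell$.
\begin{enumerate}
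\item[(i)] Let $c,c'$ take values in $[0,1]$. Suppose that, within distance $3$ of the support of $c'$, $c\ge\delta$ and both weights are $(\delta\ell)^{-1}$-Lipschitz. Then $\|H^{c'}f\|\le C\delta^{-3}\|(H^c+\ell^{-2})f\|$.
\item[(ii)] For cubes $B'\subset X$ of side at most $r$ with bounded overlap, $\ell^2\sum_{B'}\Ex_{B'}(f)^2\le C(r/\ell)\|\ell^2H_Xf\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We compare the identities \eqref{boch} for $c'$ and $c$. The sums over disjoint bonds compare directly. For $R_x^{c'}$, decompose in a cube $B$ of side $3$ containing $x$ and its neighbours. On $f_1$, \eqref{one} gives $R_x^{c'}\le C\delta^{-2}R_x^c+C\delta^{-6}\ell^{-2}H^c_B$. On $f_2$ use $R_x^{c'}\le CH_B$ and \eqref{many}. Then sum over $x$.

(ii) Let $R\asymp\sqrt{r\ell}$. Cover $X$, with bounded overlap, by cubes $B\subset X$ of side $R$, so that each $B'$ lies in some $B$ at distance at least $R/10$ from $X\setminus B$. For $f_1$, use Poincar\'e's inequality for $\nabla\psi$ on each $B'$. Then use the local $H^2$ estimate for the discrete Laplacian, with Neumann conditions on $\partial X$, and \eqref{one}. For $f_2$ use \eqref{many}. Summing over $B$ with \eqref{boch},
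\[
\sum_{B'}\Ex_{B'}(f)^2\le C(r/R)^2\|\nabla f\|_X^2+CR^2\|H_Xf\|^2 .
\]
We conclude with the spectral gap.
\end{proof}

Suppose that $\|\ell^2H_Xf\|_*\le1$. Splitting the spectrum where $\omega(K)^2\ell^2H_X=K^2$, we get for each $K$
\begin{equation}\label{tail}
f=f'+f'',\qquad\|\ell^2H_Xf'\|\le CK,\qquad\ell\|\nabla f''\|_X\le C\omega(K).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{SQ}]
Take a randomly shifted dyadic grid. With probability at least $1/2$, a given $X_{i,z}$ lies in a dyadic cube $B$ of comparable size, and then $|f|_{i,z}\le C|f|_B$. So it suffices to treat dyadic cubes.

Let $F=(P_bf)_b$, set to zero outside the dilated cubes. Consider the fields which, on each dyadic cube $B$ of side $2^n$, equal $(P_bp)_b$ for some $p\in\cP_B$. These subspaces decrease with $n$. Let $F_n$ be the orthogonal projection of $F$ on the $n$-th one. Then $F_0=F$ and $\sum_n\|F_n-F_{n+1}\|^2\le\|F\|^2$.

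Let $B$ have side $\ell=2^n$. By duality, $\ell|f|_B$ is the supremum of $\la a,f\ra$ over $a\perp\cP_B$ with $\|a\|_*\le1$. Put $u=H_B^{-1}a$. The field $(P_bu)_b$ is orthogonal to $F_n$ on $B$, so
\[
\la a,f\ra=\sum_{m<n}\sum_{b\subset B}\la P_bu,(F_m-F_{m+1})_b\ra\le\sum_{m<n}\Big(\sum_{B'}\Ex_{B'}(u)^2\Big)^{1/2}\|F_m-F_{m+1}\|_B ,
\]
where $B'$ runs over the dyadic subcubes of side $2^{m+1}$. Apply Lemma~\ref{Bo}(ii) and \eqref{tail} with $K=2^{(n-m)/4}$. The bracket has square root at most $C\ell(n-m)^{-3}$. Young's inequality concludes the proof.
\end{proof}

\subsection{Hardy inequalities}

Expand $f=\sum_A\hat f(A)\prod_{x\in A}\bar\eta_x/\sqrt\chi$. This identifies $L^2(\nu_\rho)$ with an $\ell^2$ space of finite sets, on which $P_b$ again acts by exchange. The \emph{degree} $|A|$ is preserved by $H$.

We use the cutoffs $\zeta(A)=\prod_{x\in A}(1-v(x))$ and $1-\zeta$. Here $v=\tilde v^k$, where $\tilde v\in[0,1]$ is $C/r$-Lipschitz and varies on at most $r^k$ sites. Since $|\nabla v|^2\le Cr^{-2}(v+r^{-k})$ and $\sum_{x\in A}v(x)\prod_{y\ne x}(1-v(y))\le1$, we have $\sum_b|\zeta(A^b)-\zeta(A)|^2\le Cr^{-2}$. The cutoffs enter through the identity
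\begin{equation}\label{IMS}
\la\zeta f,P_b\zeta f\ra=\la\zeta^2f,P_bf\ra+\tfrac14\sum_A|\zeta(A^b)-\zeta(A)|^2\hat f(A)\hat f(A^b).
\end{equation}

Let $X$ be a cube at scale $R\ge\ell$. Let $\cC_k$ be the family of sets with at least $k$ points and diameter at most $C\ell$. By Liggett's inequality~\cite[Proposition VIII.1.7]{Li}, the probability that $k$ given stirring particles all lie in a given set is at most its value for independent walks. With Schur's test, this gives for $t\le R^2$
\begin{equation}\label{heat}
\|1_{\cC_k}e^{-tH_X}1_{\cC_k}\|\le C(\ell^2/t)^{(k-1)d/2}.
\end{equation}
The bound for $k=2$ also holds for the family $\cC_B$ of non-empty subsets of a fixed cube $B$ at scale $\ell$. As $d\ge3$, integration in $t$ gives, for $\cC=\cC_2$ or $\cC_B$,
\begin{equation}\label{Ha}
\|1_\cC f\|\le C(\ell/R)\|f\|_1,\qquad\|1_\cC f\|\le C(\ell/R)^{3/2}\|f\|_2 .
\end{equation}
Let $X_z\subset X$ be cubes at scale $\ell$ with bounded overlap. Let $f_z^k$ be the part of $f$ with $A\subset X_z$ and $|A|\ge k$. By \eqref{IMS},
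\begin{equation}\label{Ca}
\sum_z\ell^2\|\nabla f_z^k\|_{X_z}^2\le C\|1_{\cC_k}f\|^2+C\ell^2\|1_{\cC_k}f\|\,\|1_{\cC_k}H_Xf\| .
\end{equation}

\begin{lemma}\label{osc}
Let $O$ be supported in a cube $B$ at scale $r$, and let $X\supset B$ be at scale $R$. Define the function $\bar O$ of $N_X$ by $E_XOE_X=\bar OE_X$. Then the norm of $\Lambda^{-1}(O-\bar O)\Lambda^{-1}$ at scale $R$ is at most $Cr/R$ times that of $\Lambda^{-1}O\Lambda^{-1}$ at scale $r$.
\end{lemma}

\begin{proof}
We may assume $|B|\le|X|/2$. By the spectral gap in $B$, we can replace $O$ by the function $c(N_B)$ defined by $E_BOE_B=c(N_B)E_B$. Choose $\tilde B\subset X$ uniformly with $|\tilde B|=|B|$, and match $B\setminus\tilde B$ with $\tilde B\setminus B$ at random. Let $\varsigma$ be the corresponding product of disjoint transpositions. Then $\la g,c(N_B)f\ra=\la\varsigma g,c(N_{\tilde B})\varsigma f\ra$, and $c(N_{\tilde B})$ has average $\bar O$. It remains to check that
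\[
\mathbb E\|\varsigma f-f\|^2\le\frac C{|X|}\sum_{x\in B,\,y\in X}\|P_{xy}f\|^2\le Cr^2\|\nabla f\|_X^2 .
\]
The first inequality holds because the transpositions commute. For the second, bound $\|P_{xy}f\|$ by $2\sum_b\|P_bf\|$ along a discretised segment from $x$ to $y$. Use Cauchy--Schwarz with weights $(1+t_b/r)^2$, where $t_b$ is the distance from $b$ to $B$. Their inverses sum to $Cr$ along a segment. The bond $b$ lies on at most $C|X|r(1+t_b/r)^{1-d}$ segments, and $d\ge3$.
\end{proof}

\section{Cutoffs and gates}

\begin{lemma}\label{cut}
Let $\varsigma$ be smooth, with $\varsigma'$ compactly supported in $(0,\infty)$. Let $\fm$ be the multiplication by $\varsigma(\min_{x\in A}\varrho(x)/\ell)$ or by $\varsigma(\max_{x\in A}\varrho(x)/\ell)$. There is $q(d)<1$ such that
\[
\ell^2\sum_b\|[P_b,\fm]f\|^2\le C\|f\|_q^2,\qquad\ell^2|\la g,[H,\fm]f\ra|\le C\|g\|_q\|f\|_q .
\]
The norms only need to involve the bonds of an annulus $\{\varrho/\ell\in I\}$, with $I$ a neighbourhood of the support of $\varsigma'$. The constant depends on $\varsigma$ and $I$.
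\end{lemma}

\begin{proof}
We treat the minimum, the other case being symmetric. Let $n(A)$ count the points of $A$ whose norm is within $2$ of the minimum. Set $n=0$ if the minimum is not within $2$ of $\ell\operatorname{supp}\varsigma'$. Write $\nabla_b\fm=\fm(A^b)-\fm(A)$. Then
\[
\sum_b|\nabla_b\fm|^2\le C\ell^{-2}n,\qquad\Big|\sum_b\nabla_b\fm\Big|\le C\ell^{-2}+C\ell^{-1}n1_{n\ge2},
\]
because for $n=1$ the second sum is the Laplacian of a smooth function.

Let $n(A)\ge2$ and let $x$ be one of these points. Move it inwards along its largest coordinate by successive exchanges, and call $A_t$ the set obtained after $t\le c\ell$ steps. For $t\ge C$ the moved point is the unique closest one. The next closest point then determines $t$ up to $O(1)$. So $(A_t,\text{direction})$ determines $(A,x,t)$ up to boundedly many choices. The same holds for small $t$, given the bond used. Averaging over $k$ values of $t$,
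\[
\la f,n1_{n\ge2}f\ra\le Ck^{-1}\|f\|^2+Ck\|\nabla f\|^2,\qquad1\le k\le c\ell .
\]
Optimise $k$ on each dyadic spectral interval of $\Lambda$, and use $\Lambda^2\le C\ell^{d+2}$. This gives $n1_{n\ge2}\le C\ell^{-1}\Lambda^{2q}$ for $q>(d+1)/(d+2)$. The first claim follows. Since $-2[H,\fm]f=(\sum_b\nabla_b\fm)f+\sum_b\nabla_b\fm\,\nabla_bf$, we also get $\ell^2|\la g,[H,\fm]f\ra|\le C\|g\|_q\|f\|_1$. As $[H,\fm]$ is antisymmetric, interpolation gives the second claim, with a larger $q<1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{G}]
\emph{Coherent states.} View the Hilbert space as $\bigotimes\mathbb C^2$. Let $\Omega=(\sqrt{1-\rho},e^{i\vartheta}\sqrt\rho)$, with $d\Omega$ uniform in $(\rho,\vartheta)$. The Beta integral gives
\[
E_r=(|Z_r|+1)\int|\Omega\ra\la\Omega|^{\otimes Z_r}d\Omega,\qquad\chi_r^{-1}E_r=(|Z_r|-1)\int\chi^{-1}|\Omega\ra\la\Omega|^{\otimes Z_r}d\Omega,
\]
the second on sectors where $\chi_r\ne0$. Let $B_0=Q_{0.86\ell}\setminus\square$. Every gate, and its adjoint, has the form
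\[
S=\int\mathsf k(\rho)\,|h_1\Omega\ra\la h_2\Omega|_\square\otimes(|B_0|+1)|\Omega\ra\la\Omega|^{\otimes B_0}\otimes\fm_\Omega\;d\Omega .
\]
Here $\{h_1,h_2\}$ is $\{h,1\}$ with $\mathsf k=1$, or $\{h,y^i\}$ with $\mathsf k=1/\chi$. In both cases $\mathsf k\|h_1\|_+\|h_2\|_+\le Cs$. The operator $\fm_\Omega$ acts on the remaining sites. In the basis $\{\Omega,\Omega^\perp\}$, with $A$ the set of sites in state $\Omega^\perp$, it is a cutoff as in Lemma~\ref{cut}; this is the reason for the choice of $\mathsf w_\pm$. Exchanges act in the same way in all these bases.

The map $f\mapsto\big((|B_0|+1)^{1/2}\la\Omega^{\otimes B_0}|f\big)_\Omega$ is a contraction into $L^2(d\Omega)$, and commutes with operators supported outside $B_0$. Bounds on the integrand that are uniform in $\Omega$ therefore pass to $S$. Note that $H_\square S$ is obtained by replacing $h_1$ by $Hh_1$. Bonds that meet $B_0$ kill $S$ on both sides. With $\mathsf T=\sum_{b\not\subset\square}[P_b,S]$, we obtain
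\begin{gather}
\|S\|\le Cs^0,\qquad\|\ell^2H_\square Sf\|_*\le Cs\|f\|_0,\label{g1}\\
\ell^2\sum_{b\not\subset\square}\|[P_b,S]f\|^2\le C(s^0)^2\|f\|_q^2,\qquad\ell^2|\la g,\mathsf Tf\ra|\le Cs^0\|g\|_q\|f\|_q .\label{g2}
\end{gather}
The norms in \eqref{g2} involve only bonds outside $Q_{0.86\ell}$. If $h_1\in\{1,y^i\}$, then \eqref{g1} holds with $s^0$ in place of $s$.

\emph{Items (i)--(iii).} Item (i) follows from \eqref{g1}, \eqref{g2} and $[H,S]=H_\square S-SH_\square+\mathsf T$. The first part of (ii) holds because $h$ and $y^i$ are killed by $E_{Q_{0.7\ell}}$. The next bound follows from \eqref{g1} and \eqref{g2}. For the last one, write $\la f,Sg\ra=\la\Lambda^{-2}f,(1+\ell^2H_\square)Sg\ra$. In (iii), the functions $Hp^k$ and $H_\square p^k$ do not depend on $Q_{0.7\ell}$, so $S$ kills them. Hence $HSp^k=H_\square Sp^k+\mathsf Tp^k$, and both terms are bounded using $s^0$.

\emph{Item (iv).} We may take $s=1$ and $\max w_i=1$. Consider the cubes $B=X_{j+1-k,z}$, $k\ge1$, that meet $Q_{0.95\ell}$, and put $\mathsf n_k(f)^2=\ell^2\sum_B|f|_B^2$. Lemma~\ref{SQ}, \eqref{om} and Lemma~\ref{Bo}(ii) give
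\begin{equation}\label{nk}
\sum_k\mathsf n_k(f)^2\le C\|f\|_1^2,\qquad\mathsf n_k(f)\le C\omega(K)\|f\|_1+KL^{Ck}\|f\|_0,\qquad\mathsf n_k(f)\le CL^{-k/2}\|f\|_2 .
\end{equation}
Call $B$ \emph{inner} if it meets $Q_{0.75\ell}$, and then set $S^B=S$. Otherwise $B$ is \emph{outer}, and $S^B$ is the part of the $r$-integral for which $B$ meets both $Z_r$ and its complement. For outer $B$, $\|S^B\|\le CL^{-k}$. The other values of $r$ give operators which commute with $W_B$, or are killed by it on both sides. So $[W_B,S]=[W_B,S^B]$ in all cases. Let $\mathsf m_k(f)^2=\ell^2\sum_B|S^Bf|_B^2$, and let $\mathsf m_k^*$ be its analogue for $S^*$. Then
\[
\ell^2|\la g,[W,S]f\ra|\le\sum_k\big(\mathsf n_k(g)\mathsf m_k(f)+\mathsf m_k^*(g)\mathsf n_k(f)\big).
\]
We claim that, for all $n\ge1$ and $K\ge1$,
\begin{equation}\label{claim}
\Big(\sum_{k\ge n}\mathsf m_k(f)^2\Big)^{1/2}\le C_Ln^{-3}\|\Lambda_Kf\| .
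\end{equation}
This suffices. Indeed, the $\mathsf m_k$ are then summable. For $k\le\log K'$ use the second bound of \eqref{nk} on $g$, and for $k>\log K'$ use the first with \eqref{claim}. This gives $\sum_k\mathsf n_k(g)\mathsf m_k(f)\le C_L\|\Lambda_{K'}g\|\,\|\Lambda_Kf\|$. The other sum is symmetric.

For inner cubes, apply \eqref{tail} to $Sf$ on $\square$, with parameter $L^{n/4}$, using \eqref{g1}. Lemmas~\ref{SQ} and~\ref{Bo}(ii) then give \eqref{claim} with $\|f\|_0$ on the right.

For an outer cube and $b\subset B$, one has $P_bS^B=[P_b,S]+S^BP_b$. By \eqref{g2} and \eqref{om}, the outer part of $\mathsf m_k$ satisfies
\begin{equation}\label{mk}
\mathsf m_k(f)\le C\|f\|_q+CL^{-k}\|f\|_1,\qquad\mathsf m_k(f)\le C\|f\|_q+CL^{-k}\omega(K)\|f\|_1+KL^{Ck}\|f\|_0 .
\end{equation}
We need one more bound. If $h_1=h$, write $S=OS^\circ$, where $S^\circ$ has $h_1$ replaced by $1$ or by a normalised $y^i$. The operator $O$ is supported in $Q_{0.75\ell}$. In each sector it has rank one and sends this function to $h$, and it is bounded by (E). Otherwise put $S^\circ=S$. As $O$ commutes with operators on outer cubes, $\mathsf m_k(f)\le C\mathsf n_k(S^\circ f)+C\mathsf n_k(f)$. By \eqref{g1} and \eqref{g2}, $\|S^\circ f\|_{2-q}\le C\|f\|_2$. Interpolating in \eqref{nk}, we get $\mathsf m_k(f)\le CL^{-ck}\|f\|_2$ for some $c>0$.

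Use this at low frequencies, and the first bound of \eqref{mk} at high frequencies. We get $\mathsf m_k(f)\le CL^{-c'k}\|f\|_1$. If $L^k\ge K$, this is at most $CL^{-c'k/2}\|\Lambda_Kf\|$. If $L^k<K$, use the second bound of \eqref{mk} and $\|f\|_q\le K^{-2}\|f\|_1+K^C\|f\|_0$. This gives $\mathsf m_k(f)\le CL^{-k}(\omega(K)\|f\|_1+K^C\|f\|_0)$. Hence \eqref{claim} holds.
\end{proof}

\section{Local Poisson equations}

\begin{proof}[Proof of Lemma~\ref{Po}]
Constants may depend on $m$. Let $a$ be supported in $\{\varrho\le\alpha\ell\}$, and let $\alpha'>\alpha$. We construct $u$, supported in $\{\varrho\le\alpha'\ell\}$, such that for some $q'<1$
\begin{equation}\label{res}
\|u\|_0\le C\min\big(K^{1/2}\|a\|_{-1},\|a\|_0\big),\qquad\|(1+K^{-1}\ell^2H)u-a\|_{-q'}\le CK^{-m-1}\|a\|_{-1}.
\end{equation}
Apply this $m$ times, with radii increasing from $0.66$ to $0.7$, to get $u_1,\dots,u_m$. Then $h=K^{-1}\sum u_k$ has the required properties, by telescoping.

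Let $\delta(x)=(\alpha'-\varrho(x)/\ell)/(\alpha'-\alpha)$ and $\mathcal Z_k=\{\delta\le2^{-k}\}$. Fix $k_0=4m+16$, and let $2^{k_*}\asymp\sqrt\ell$. Set $\vartheta=\min(1,4^{k_0}\delta^2)$ on bonds outside $\mathcal Z_{k_*+3}$, and $\vartheta=0$ on the others. Define $u=(1+K^{-1}\ell^2H^\vartheta)^{-1}a$. The first bound in \eqref{res} is the energy estimate, which also gives $\ell\la u,H^\vartheta u\ra^{1/2}\le CK\|a\|_{-1}$.

For $k\le k_*$, let $\zeta_k=1-\prod_{x\in A}(1-v_k(x))$, where $v_k=1$ near $\mathcal Z_{k+1}$ and $v_k$ is supported inside $\mathcal Z_k$. Then $\zeta_ka=0$ and $\sum_b\vartheta_b|\nabla_b\zeta_k|^2\le C\ell^{-2}$. Iterating \eqref{IMS},
\begin{equation}\label{dec}
\|\zeta_ku\|^2+K^{-1}\ell^2\la\zeta_ku,H^\vartheta\zeta_ku\ra\le(C/K)^k\|u\|^2 .
\end{equation}
Write $1-\vartheta=\sum_{k=k_0}^{k_*}c_k+c_\infty$. Here $c_k$ is $C2^k/\ell$-Lipschitz and supported in $\mathcal Z_{k-1}\setminus\mathcal Z_{k+1}$, and $c_\infty$ is supported in $\mathcal Z_{k_*}$. By \eqref{dec},
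\[
\|\ell^2H^{c_k}u\|_{-1}\le C^kK^{2-k/2}\|a\|_{-1}.
\]
The same bound, with $k=k_*$, holds for $\|\ell^2H^{c_\infty}u\|_0$, because $\ell^{d+2}\le C^{k_*}$.

It remains to gain some regularity. Let $\fm$ be a cutoff from Lemma~\ref{cut} with $\fm a=0$, equal to one on sets that meet $\mathcal Z_1$. Then $(1+K^{-1}\ell^2H^\vartheta)\fm u=K^{-1}\ell^2[H,\fm]u$. So $\fm u$ has norm at most $CK\|a\|_{-1}$ in the space of index $2-q$ built on $H^\vartheta$. By Lemma~\ref{Bo}(i), $\ell^2H^{c_k}$ maps the space of index $2$ to $\|\cdot\|_0$ with norm $C^k$. It also maps the space of index $1$ to $\|\cdot\|_{-1}$ with norm $C^k$. As $H^{c_k}u=H^{c_k}\fm u$, we get $\|\ell^2H^{c_k}u\|_{-q}\le C^kK\|a\|_{-1}$. With $q'=(1+q)/2$, interpolation gives
\[
\|\ell^2H^{c_k}u\|_{-q'}\le C^kK^{2-k/4}\|a\|_{-1}.
\]
Summing over $k\ge k_0$ proves \eqref{res}.
\end{proof}

\section{Averaging estimates}

\begin{proof}[Proof of Lemma~\ref{odd}]
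Let $\ell=\ell_j$ and $\phi_z=\phi_{j,z}$. We pair $T\varphi=\sum_zT(\phi_z\varphi)$ with a function $f$, and separate degrees.

\emph{Degree at least two.} By Cauchy--Schwarz, the pairing is at most $Cy(\kappa_R/\ell)(\sum_z\|f_z^2\|_1^2)^{1/2}$, with norms at scale $\ell$. By \eqref{Ha}, the last factor is at most $C(\ell/R)\|f\|_1$. By \eqref{Ha} and \eqref{Ca}, it is also at most $C(\ell/R)^{3/2}\|f\|_2$.

\emph{Degree zero.} By periodicity, $\nu_\rho(T\varphi)=\nu_\rho(T(\phi(\cdot/2\ell)\varphi^{\rm per}))$. Constants contribute nothing, by oddness. So \eqref{per} bounds the mean by $Cy(\kappa_\ell/\ell)(\ell/R)^2$.

\emph{Degree one.} Let $B_z(\varphi,\psi)=\chi^{-1}\la T(\phi_z\varphi),Y(\psi)\ra$, and let $\|\cdot\|_z$ be the $\ell^2$ norm on a cube at scale $\ell$ around $z$. Then
\[
|B_z(\varphi,\psi)|\le Cy\ell^{d/2-1}\max_{k\le d+2}\ell^k\|\nabla^k\varphi\|_\infty\big(\|\psi\|_z+\ell\|\nabla\psi\|_z\big).
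\]
By symmetry $B_z(1,1)=0$. Among the linear functions, only $x^e=(x-z)\cdot e$ pairs with $1$. Define
\[
\lambda(T)=-2\ell^{-d}\avg_z\big[B_z(1,x^e)-B_z(x^e,1)\big].
\]
Then $\lambda(\cI)=1$, and $\lambda=-2\hat D_j^i$ in the two examples. We may thus assume $\lambda(T)=0$. Replacing $\varphi,\psi$ by constants near each $z$ costs $Cy\ell^{d/2}(\|\nabla\psi\|_z+R^{-1}\|\psi\|_z)$. Summing over $z$ gives the bound in $\|\cdot\|_{-1}$. Replacing them by affine functions costs
\[
Cy\ell^{d/2+1}\big(\|\nabla^2\psi\|_z+R^{-1}\|\nabla\psi\|_z+R^{-2}\|\psi\|_z\big).
\]
Up to errors of this size, the affine terms add up to a multiple of $\lambda(T)\sum_x\varphi\,\nabla_e\psi$, after a summation by parts. This vanishes. Since $\|\nabla^2\psi\|\le C\|\Delta\psi\|$ with Neumann conditions on a cube, we obtain the bound in $\|\cdot\|_{-2}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{even}]
Let $\ell=\ell_j$, $\gamma=\gamma_j$ and $g_z=H_z^{-1}V_{j,z}1$, so that $\|\nabla g_z\|\le C\gamma/\ell$. With $\phi_b=\phi(b/R)$ and $f_z=f_z^1$,
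\begin{equation}\label{pair}
\la a^0,f\ra=R^2\sum_z\sum_{b\subset X_{j,z}}\phi_b\la P_bg_z,P_bf_z\ra\le C\gamma RL^{d/2+1}\Big(\sum_z\|\nabla f_z\|^2\Big)^{1/2}.
\end{equation}
This gives the first claim. Now let $\|f\|=1$, with $f$ in the spectral subspace. We again separate degrees.

\emph{Degree at least four.} By \eqref{heat} with $t=R^2/K^2$, and \eqref{Ca}, $\sum_z\|\nabla f_z\|^2\le CK^C\ell^{-2}L^{-3d}$. So \eqref{pair} is at most $CK^C\gamma L^{2-d}$.

\emph{Reduction to smooth functions in degree $n\le3$.} As $R\to\infty$, $f$ is within $o(1)$, in $\|\cdot\|_1$, of a function with coefficients $R^{-nd/2}\psi(x_1/R,\dots,x_n/R)$. Here $\psi$ is a symmetric combination of Neumann cosines of frequency at most $CK$. To see this, extend $\hat f$ to coinciding points by its value at a nearby set. The extension has bounded energy for independent walks. So it is approximated in $\ell^2$, uniformly, by finitely many symmetrised cosines. Each of these, normalised, is an eigenfunction of $R^2H_\square$ up to an error $O(R^{-d/2})$, which comes from adjacent points. Those with eigenvalue above $2K^2$ are therefore asymptotically orthogonal to $f$. The remaining difference is $o(1)$ in $\|\cdot\|_0$ and $O(1)$ in $\|\cdot\|_2$, hence $o(1)$ in $\|\cdot\|_1$. By the first claim it is negligible for $\ell_0$ large. Any fixed number of derivatives of $\psi$ is bounded by $CK^C$.

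\emph{Degree three.} Here $\sum_z\|\nabla f_z\|^2\le CK^CR^{-2}L^{-2d}$. So \eqref{pair} is at most $CK^C\gamma L^{1-d/2}$.

\emph{Degree two.} Let $F_i(x,y)$ be $\phi(x)$ times the centred difference quotient of $\psi$ in $x_i$, with step $1/R$. Then \eqref{pair} equals
\[
R^{1-d}\sum_z\sum_i\sum_{b\parallel e_i}\sum_y\Omega_z(b,y)F_i(b/R,y/R),\qquad\sum_{b,y}|\Omega_z(b,y)|\le C\gamma\ell^{d-1},
\]
where $\Omega_z$ is read off from the coefficients of $g_z$. Expand $F_i$ to first order at $(z,z)/R$. The remainder contributes $O(K^C\gamma/L)$. The constant term vanishes by reflection symmetry, and only derivatives in the direction $i$ survive. Write the linear term as
\[
R^{-1}\big[(b-z)_i(\partial_{x_i}+\partial_{y_i})F_i+(y-b)_i\,\partial_{y_i}F_i\big].
\]
The first part is a total derivative along the diagonal. Its Riemann sums over each colour contribute $O(K^C\gamma/L)$. In the second part, $\avg_z\sum\Omega_z(b,y)(y-b)_i$ is a fixed multiple of $\ell^d\hat\sigma_j^i$, as one sees by taking $\psi=(x_i-y_i)^2$. It contributes $O(K^C(\hat\sigma_j+\gamma/L))$.

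\emph{Degree one.} Now \eqref{pair} equals $R^{1-d/2}\sum_z\sum_i\sum_{b\parallel e_i}\Omega_z(b)F_i(b/R)$. Here $\sum_b|\Omega_z(b)|\le C\gamma\ell^{d/2-1}$, and the sum of $\Omega_z$ over the bonds of each direction vanishes by symmetry. By periodicity and \eqref{per} with $k=d+2$, it is $O(K^C\gamma/L)$.

Since $d\ge3$, every error is at most $CK^CL^{-1/2}\gamma$.
\end{proof}

\end{document}
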